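\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{subsection}

\newcommand{\wpet}{Weil-Petersson}
\def\tec{Teichm\"uller\ }
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathcal L}
\newcommand{\SC}{\mathcal C}
\newcommand{\SH}{\mathcal H}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}

\begin{document}

\title{\wpet\ Isometric Embeddings\\ and Totally Geodesic Submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Write $F_{g,n}$ for the oriented surface of genus $g$ with $n$ punctures, and
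$T_{g,n}$ for its \tec space. Masur and Wolf \cite{MW} proved that if
$3g-3+n>1$ and $(g,n)\ne(1,2)$, then all \wpet\ isometries of $T_{g,n}$ come
from the extended mapping class group. Wolpert \cite{Wol03} shortened the proof,
and Brock and Margalit \cite{BM} treated the remaining types. More is known for
the \tec metric: Earle and Kra \cite{EK} classified the isometries between open
sets, and Benirschke and Serv\'an \cite{BS} the isometric embeddings of one \tec
space in another. Our first aim is to do both for the \wpet\ metric. The answer
contains one sporadic family.

A finite orbifold covering $F_{g',n'}\to O$ induces a map $T(O)\to T_{g',n'}$.
We identify $T(O)$ with the \tec space of the underlying marked surface.

\begin{thmA}
Let $3g-3+n>1$, let $U\subset T_{g,n}$ be open and connected, and let
$f:U\to T_{g',n'}$ multiply \wpet\ distances by a constant $\sqrt c>0$. Up to an
orientation reversing mapping class, $f$ is the restriction of the map induced by
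a finite orbifold covering $F_{g',n'}\to O$, where either
\begin{enumerate}
\item[(i)] $O$ is $F_{g,n}$, or its quotient by the hyperelliptic involution when
$(g,n)$ is $(1,2)$ or $(2,0)$, and $c=\chi(F_{g',n'})/\chi(F_{g,n})$; or
\item[(ii)] $(g,n)=(0,5)$, $O$ is the sphere with five cone points of order two,
$n'=0$ and $c=g'-1$.
\end{enumerate}
Conversely, each of these maps multiplies \wpet\ distances by $\sqrt c$.
\end{thmA}

In particular a distance preserving map $U\to T_{g',n'}$ is the restriction of an
extended mapping class, unless it is the restriction of one of the isometric
embeddings $T_{0,5}\to T_{2,0}$ given by (ii).

One would like to drop the assumption that the source is a \tec space. Let
$h:\ov{F'}\to\ov F$ be a branched covering of the compactifications of two
punctured surfaces. Suppose that the preimage of the punctures of $F$ is the
union of the punctures of $F'$ and the ramification points. We call the image of
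the pull-back map $T(F)\to T(F')$ a {\it covering locus}. Serv\'an \cite{Ser}
proved that \wpet\ totally geodesic subvarieties of moduli space are locally
rigid, and asked whether they all come from covering loci. Hu and Zuo \cite{HZ}
recently proved this for algebraic curves, showed that there are finitely many
such curves in each moduli space, and asked about finiteness in higher dimensions.
We prove the following, with no assumption of algebraicity.

\begin{thmB}
Let $M\subset T_{g,n}$ be a closed connected complex submanifold which is totally
geodesic for the \wpet\ metric. Then $M$ contains the \tec disk through any two of
its points. If $\dim_\C M=1$, then $M$ is a covering locus.
\end{thmB}

By Wright's theorem \cite{Wr} on \tec totally geodesic submanifolds, it follows
that each such $M$ of dimension at least two projects to an algebraic subvariety
of moduli space, and that only finitely many subvarieties arise. This answers the
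question of Hu and Zuo. According to a recent preprint of Jia \cite{Jia}, \tec
totally geodesic submanifolds of dimension at least three are covering loci.
Granting that result, Theorem~B answers Serv\'an's question affirmatively in every
dimension but two. In dimension two the answer is no.

\begin{thmC}
There is a closed connected complex surface $M\subset T_{1,3}$ which is totally
geodesic for the \wpet\ metric and is not a covering locus.
\end{thmC}

The surface is given by two linear equations in Fenchel-Nielsen coordinates. It
was suggested by the flex locus of McMullen, Mukamel and Wright \cite{MMW}. We
expect that it is a lift of that locus, but we neither prove nor use this. We do
not classify the examples of dimension two, or real totally geodesic submanifolds.
No proof below depends on \cite{HZ} or \cite{Jia}.

The arguments run as follows. Harmonic maps give a family of holomorphic disks in
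\tec space. We show that the small ones satisfy an equation involving only the
\wpet\ metric, and so cannot leave a totally geodesic complex submanifold to which
they are initially adapted. The large ones converge to \tec disks. This gives the
first half of Theorem~B, and shows that the map of Theorem~A is a \tec isometry.
By \cite{BS} it comes from a branched covering, and we read off the ramification
from long flat cylinders. For Theorem~C we construct a real submanifold which is
invariant under many twist flows. Grafting it gives a complex analytic set of
projective structures, which we show to be an affine bundle over the submanifold.

Several ideas are borrowed. The disks are the complex landslides of Bonsante,
Mondello and Schlenker \cite{BMS}, and their equation is that of the twistor lines
in Feix's construction \cite{Fei}. Claim~\ref{holo} is the argument of Siu
\cite{Siu} and Schumacher \cite{Sch}. For algebraic curves, the equality of
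cylinder heights used in \S3 is due to Hu and Zuo. The transform in \S2.3 is a
middle convolution \cite{Katz}, and Lemma~\ref{pairing} is in the spirit of Dumas
\cite{Dum}.

\subsection{Projective structures and the \wpet\ metric}

Let $F$ have finite type and put $T=T(F)$. If $F$ is disconnected, $T$ is a product
and carries the product metric. For $X\in T$ let $\rho$ be the metric of curvature
$-1$, and $Q(X)$ the space of integrable holomorphic quadratic differentials. A
Beltrami differential $\mu$ defines a tangent vector $[\mu]$, paired with
$q\in Q(X)$ by $\int\mu q$. If $\|\mu\|_\infty<1$ it also defines a point
$X^\mu\in T$. The \wpet\ dual of $q$ is $q^\sharp=[\bar q/\rho]$, and
$\|q^\sharp\|^2=\int|q|^2/\rho$. The \tec disk of $q$ is
$D_q(\zeta)=X^{\zeta\bar q/|q|}$, $|\zeta|<1$.

Since the metric is K\"ahler, a complex submanifold $M$ is totally geodesic if and
only if $TM^\perp$ is a holomorphic subbundle. The annihilator of $T_XM^\perp$ is
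\[
V_X=\{q\in Q(X):q^\sharp\in T_XM\}.
\]

Let $\sigma(X)$ be the Fuchsian projective structure on $X$. The structures
$\sigma(X)+\phi$, with Schwarzian derivative $\phi\in Q(X)$, form a holomorphic
affine bundle $\pi:P\to T$. Let $\sigma(X,Y)$ be the structure on $X$ given by the
quasi-Fuchsian group uniformizing $X$ and $\ov Y$. It is holomorphic in $X$ and
antiholomorphic in $Y$, and $\sigma(X,X)=\sigma(X)$. The section $\sigma$ is real
analytic, and by \cite{ZT}, \cite{McM00} there is a universal constant $c_0\ne0$
with
\begin{equation}\label{dbar}
\bar\p_v\sigma=c_0\,q\qquad\text{for }v=q^\sharp .
\end{equation}
All of this holds for orbifolds, by passing to a finite cover.

\subsection{Harmonic maps and \tec disks}

We recall some facts on harmonic maps (\cite{Wolf}, \cite{Loh}, \cite{Wan}). For
$q\in Q(X)$ there is a unique conformal metric $\eta$, with $\log(\eta/\rho)$
bounded, such that
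\[
(\log\eta)_{z\bar z}=\tfrac12(\eta-|q|^2/\eta).
\]
The Beltrami differential $\nu_q=\bar q/\eta$ has $\|\nu_q\|_\infty<1$. For
$|\zeta|=1$, the metric $\eta|dz+\zeta\nu_qd\bar z|^2$ is the hyperbolic metric of
$X^{\zeta\nu_q}$. The linearized equation is invertible on bounded H\"older
functions, so $\nu_q\in L^\infty$ is real analytic in $q$. Computing the area gives
\[
0\le\int(\eta-|q|)\le\int(\eta-|q|^2/\eta)=2\pi|\chi(F)|.
\]
Applied to $tq$, this shows that $\nu_{tq}\to\bar q/|q|$ in measure as
$t\to\infty$.

Consider the holomorphic disk $W_q(\zeta)=X^{\zeta\nu_q}$, $|\zeta|\le1$, and the
$(1,0)$-form $\vartheta=\sigma-\sigma(\cdot,X)$ on $T$.

\begin{lem}\label{stationary}
For small $q$, the restriction of $\vartheta\circ W_q$ to the unit circle extends to
a meromorphic family of covectors along $W_q$. Its only pole is a simple pole at
$0$, with residue $-q/2$.
\end{lem}

\begin{proof}
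Let $w$ be the normalized quasiconformal map with coefficient $\zeta\nu_q$ on the
upper half plane and $0$ on the lower. It is a projective chart for
$\sigma(W_q(\zeta),X)$, and $w$ and its $z$-derivatives are holomorphic in $\zeta$.
Let $|\zeta|=1$ and put
\[
\theta=\eta^{1/2}(dz+\zeta\nu_qd\bar z)=e^s\,dw,\qquad
a=\tfrac12(\bar\p-\p)\log\eta ,
\]
so that $e^s=\eta^{1/2}/w_z$. As $q$ is holomorphic, $d\theta=a\wedge\theta$. Hence
$ds-a=b\,dw$, and comparing $dz$-components gives
\[
b\,w_z=(\log\eta)_z-w_{zz}/w_z .
\]
Thus $b$ extends holomorphically to $|\zeta|\le1$.

The hyperbolic metric is $e^u|dw|^2$ with $u=s+\bar s$. Since $a$ is imaginary,
$u_w=b$. Liouville's equation then gives $db=u_{ww}\,dw+\frac12e^s\bar\theta$,
whose $dz$-component is $b_z=u_{ww}w_z+q/(2\zeta w_z)$. In the chart $w$ we have
$\vartheta=u_{ww}-\frac12u_w^2$. Therefore
\begin{equation}\label{pole}
\vartheta(w)\,w_z^2=b_zw_z-\tfrac12(bw_z)^2-\frac q{2\zeta}.
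\end{equation}
Choose compactly supported $\mu_j$ representing a basis of $T_XT$. For small $q$,
the derivatives of $X^{\zeta\nu_q+t\mu_j}$ at $t=0$ form a holomorphic frame along
$W_q$. The value of $\vartheta$ on the $j$th vector is the integral of
(\ref{pole}) against $\mu_j$, and the lemma follows.
\end{proof}

\begin{prop}\label{disks}
Let $M\subset T$ be a totally geodesic complex submanifold, not necessarily
closed. Let $X\in M$, and let $q\in V_X$ be nonzero on each component of $X$. Then
$D_q(\zeta)\in M$ for small $\zeta$.
\end{prop}

\begin{proof}
As $TM^\perp$ is holomorphic, there are holomorphic coordinates $(x,y)$ centered at
$X$ such that $M=\{y=0\}$, the vectors $\p/\p y_a$ span $TM^\perp$ along $M$, and
they are orthonormal at $X$. Put $p_a=\vartheta(\p/\p y_a)$. By (\ref{dbar}),
$p_a(x,0)$ is holomorphic and $\p p_a/\p\bar y_b=c_0\delta_{ab}$ at $X$. So
\[
p_a=k_a+c_0\bar y_a+O\big((|x|+|y|)|y|\big),\qquad k_a\text{ holomorphic.}
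\]
Restrict these functions to $W_{tq}$, with $t$ small. Since $q$ annihilates
$\p/\p y_a$, Lemma~\ref{stationary} shows that $p_a$ extends holomorphically from
the unit circle to the disk. Also $y(0)=0$. Hence $\sum(p_a-k_a)y_a$ has mean zero
on the circle, which gives
\[
|c_0|\int_{S^1}|y|^2\le O(|t|)\int_{S^1}|y|^2 .
\]
Thus $W_{tq}$ lies in $M$ for small $t$.

Now fix a small $\zeta$. The points $X^{\zeta\nu_{tq}}$ stay in the coordinate
neighborhood for all $t$. Their $y$-coordinate is real analytic in $t$, so it
vanishes identically. As $t\to\infty$ they converge to $D_q(\zeta)$.
\end{proof}

\subsection{Long cylinders}

Let $X$ be connected and $0\ne q\in Q(X)$. Call the zeros of $q$ and the punctures
{\it singular points}. By a {\it cylinder} we mean a maximal horizontal cylinder
free of singular points. Let $(X_t,q_t)$, $t\ge1$, be obtained by multiplying
vertical lengths by $t$, and regard
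\[
b_t=t^{-2}|q_t|/\rho_t
\]
as a function on $X$. Means are taken with respect to the area $|q|$.

\begin{lem}\label{cyl}
{\rm(a)} The $b_t$ are uniformly bounded and converge almost everywhere. The limit
$b$ is zero outside the cylinders, and is $(H/\pi)^2\sin^2(\pi y/H)$ on a cylinder
$0<y<H$. So its mean on that cylinder is $H^2/2\pi^2$.

{\rm(b)} Let $a_t,a'_t$ be uniformly bounded real functions converging almost
everywhere to $a,a'$. If $[a_t\bar q_t/|q_t|]=[a'_t\bar q_t/|q_t|]$ for all $t$,
then $a$ and $a'$ have the same mean on each cylinder.
\end{lem}

\begin{proof}
(a) The norm $\|q_t\|_1$ is $O(t)$, and the systole of $X_t$ is at least a constant
times $1/t$. The mean value inequality therefore gives $\sup|q_t|/\rho_t=O(t^2)$.

If $b_t\ge\epsilon$ at a point, Cauchy's estimates give $b_t\ge\epsilon/2$ on a
hyperbolic ball of definite radius about it. The point is then at flat distance at
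least $c(\epsilon)t$ from the singular points of $X_t$. Outside the cylinders,
almost every horizontal leaf accumulates on singular points, so that this distance
is $o(t)$. Thus $b_t\to0$ there. At height $y$ in a cylinder the distance is at most
$t\min(y,H-y)+O(1)$.

On a cylinder, the Schwarz lemma gives $b_t\ge(H/\pi)^2\sin^2(\pi y/H)$. In the
coordinate $\xi=x/t+iy$ on its universal cover, $\rho_t=b_t^{-1}|d\xi|^2$. These
metrics of curvature $-1$ are locally bounded above and below, so they subconverge
smoothly. Their periods tend to zero, so a limit depends only on $y$. By the
previous paragraph its density tends to infinity at $y=0$ and $y=H$. It is
therefore the hyperbolic metric of the strip.

(b) Let $\gamma$ be the core of a cylinder. Write the corresponding annular cover of
$X_t$ as the strip $0<\operatorname{Im}\omega<\pi$ modulo translation by
$\ell_\gamma$. By Gardiner's formula \cite{Gar}, $d\log\ell_\gamma[\mu]$ is twice
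the Euclidean mean of $\operatorname{Re}\mu(\omega)$ over this annulus. By (a), the
lifted inclusions $\xi\mapsto\omega$ are asymptotically isometric, and the geodesic
curvature of the middle circle tends to zero. After real translations they thus
converge to $\pi\xi/H$. So $d\log\ell_\gamma[a_t\bar q_t/|q_t|]$ tends to twice the
mean of $a$ on the cylinder, and likewise for $a'$.
\end{proof}

\section{Proof of Theorem A}

\subsection{Reduction to a branched covering}

The map $f$ sends geodesics to geodesics and preserves angles. So it is a smooth
totally geodesic immersion which multiplies the metric tensor by $c$.

\begin{claim}\label{holo}
$f$ is holomorphic or antiholomorphic.
\end{claim}

\begin{proof}
For $u$ of type $(1,0)$, split $df(u)=A_u+B_u$ into types $(1,0)$ and $(0,1)$. The
source is K\"ahler, so $R(u,v,\bar u,\bar v)=0$ for any two such vectors. As $f$ is
totally geodesic, the target satisfies
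$\sum R_{i\bar jk\bar l}\,\xi^{i\bar j}\ov{\xi^{l\bar k}}=0$, where
$\xi=A_u\otimes B_v-A_v\otimes B_u$.

Put $K(z,w)=\sum\xi^{i\bar j}\mu_i(z)\ov{\mu_j(w)}$, where the $\mu_i$ are a basis of
harmonic Beltrami differentials. By the Tromba-Wolpert curvature formula (see
\cite{Wol12}) the sum is a nonzero multiple of
\[
\iint G(z,w)\Big(K(z,z)\ov{K(w,w)}+|K(z,w)|^2\Big),
\]
where $G>0$ is the kernel of the positive operator $(2-\Delta)^{-1}$. Hence
$\xi=0$. If $A$ and $B$ were both nonzero, we could choose $u$ with $A_u\ne0$ and
$B_u\ne0$, and every $df(v)$ would be a multiple of $df(u)$. This is impossible in
dimension at least two.
\end{proof}

From now on $f$ is holomorphic. Define a linear injection $\Phi:Q(X)\to Q(f(X))$ by
\begin{equation}\label{Phi}
df(q^\sharp)=(\Phi q)^\sharp .
\end{equation}
Then $f^*\Phi q=cq$.

\begin{claim}
$f$ extends to a holomorphic totally geodesic homothety on all of $T_{g,n}$, and
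$f\circ D_q=D_{\Phi q}$ for all $X$ and $0\ne q\in Q(X)$.
\end{claim}

\begin{proof}
The graph of $f$ is totally geodesic in $T(F_{g,n}\sqcup F_{g',n'})$, and its space
$V$ consists of the pairs $(q,\Phi q)$. By Proposition~\ref{disks},
$f(D_q(\zeta))=D_{\Phi q}(\zeta)$ for small $\zeta$.

The image of $\Phi$ is the annihilator of the normal bundle, which is holomorphic.
Since $f^*\Phi=c$, the bundle map $\Phi$ is holomorphic. By (\ref{dbar}) and
(\ref{Phi}), so is
\[
\Psi(\sigma(X)+\phi)=\sigma(f(X))+\Phi\phi .
\]
The maps $\Psi\sigma(X,Y)$ and $\sigma(f(X),f(Y))$ are holomorphic in $X$,
antiholomorphic in $Y$, and equal on the diagonal. So they are equal.

Fix $X\in U$, let $B(Y)=\sigma(X,Y)-\sigma(X)$ be the (antiholomorphic) Bers
embedding, and let $B'$ be the one based at $f(X)$. We have shown that
$B'\circ f=\Phi\circ B$ on $U$. The identity
$\Phi B(D_q(\zeta))=B'(D_{\Phi q}(\zeta))$ holds for small $\zeta$, hence for all
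$\zeta$. These disks cover $T_{g,n}$, so $B'^{-1}\Phi B$ is defined everywhere. It
extends $f$, and is a totally geodesic homothety by real analyticity. The first
paragraph now applies at every point.
\end{proof}

Thus $f$ is an isometric embedding for the \tec metrics. Let $O$ be as in (i), and
regard $T_{g,n}$ as $T(O)$. This at most rescales the metric, and we rescale $c$
accordingly. The underlying marked surface $F$ of $O$ has type $(g_0,n_0)$ with
$2g_0+n_0\ge5$. For such types the theorem of Benirschke and Serv\'an
\cite[Theorem~1.1]{BS} says that there is a branched covering
$h:\ov{F}_{g',n'}\to\ov F$ such that $f$ is given by pulling back complex structures
by $h$. In particular $df[\mu]=[h^*\mu]$.

The Beltrami differential $h^*(\bar q/|q|)$ has norm one and is equivalent to
$\ov{\Phi q}/|\Phi q|$. By unique extremality the two are equal, so
\[
\Phi q=\kappa\,h^*q,\qquad\kappa>0 .
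\]
Pairing with $df[\bar q/|q|]$ gives $\kappa=c/\deg h$.

The definition in \cite{BS} allows branch values and images of punctures at auxiliary
points of $F$, whose position does not affect $f(X)$. No such point occurs here.
Indeed, ratios of elements of $Q(X)$ separate points, so $\Phi$ determines the
holomorphic map $h$, and these values cannot move while $X$ is fixed. Finally
$h^*Q(X)\subset Q(f(X))$, so every point over a marked point of $F$ is a puncture or
a ramification point.

\subsection{The ramification}

For a simple closed curve $\gamma$ on $F$, let $q$ be a Jenkins-Strebel differential
with one cylinder, of core $\gamma$ and height $H$. The preimage of this cylinder is
a union of annuli of height $H$. Two of them belong to one cylinder of $h^*q$
exactly when the component $K'$ of the preimage of the critical graph which lies
between them has no singular point.

Points over a zero of $q$, or over a marked point which is not a pole, are
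singular. So for such a $K'$, the image $h(K')$ is an arc joining two poles. Thus
$\gamma$ bounds a disk with two marked points, and the points of $K'$ over them are
unpunctured and have local degree two. This can happen on only one side of $\gamma$.
Each cylinder of $h^*q$ therefore has height $k'H$, with $k'\in\{1,2\}$.

In the same way the lift of $q$ to $F_{g,n}$ has cylinders of height $kH$. Here $k=2$
if $\gamma$ bounds a disk whose marked points are two cone points of $O$, and $k=1$
otherwise.

Stretch both surfaces by $t$, and put $q'_t=h^*q_t$. Equation (\ref{Phi}) reads
\[
\big[(b_t\circ h)\,\bar q'_t/|q'_t|\big]=\big[\kappa\,b'_t\,\bar q'_t/|q'_t|\big].
\]
By Lemma~\ref{cyl}, every cylinder of $h^*q$ satisfies
\[
k^2=\kappa\,k'^2 .
\]
If $F$ is not of type $(0,5)$, some $\gamma$ bounds no disk with two marked points.
Then $k=k'=1$ and $\kappa=1$. If $(g,n)=(1,2)$, both $k=1$ and $k=2$ occur, and again
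$\kappa=1$. If $(g,n)=(0,5)$, then $k=1$, and $\kappa$ is $1$ or $\frac14$.

Suppose $\kappa=\frac14$. Then $k'=2$ for all curves and cylinders. So every point
over a marked point is unpunctured and has local degree two, which is case (ii).

Suppose $\kappa=1$. Then $k'=k$, so every point over a cone point of $O$ is
unpunctured and has local degree two. Hence $h^*\rho$ is the complete hyperbolic
metric on the complement in $f(X)$ of the preimage of the cusps. By the Schwarz
lemma it is at least the hyperbolic metric $\rho'$ of $f(X)$. Pairing (\ref{Phi})
with $h^*q$ gives
\[
\int|h^*q|^2/h^*\rho=\int|h^*q|^2/\rho' .
\]
So $h^*\rho=\rho'$, and $h$ is an orbifold covering. This is case (i).

\subsection{Five marked points}

We turn to the converse. An orbifold covering preserves harmonic Beltrami
differentials, so it multiplies the \wpet\ metric of $T(O)$ by its degree. For a
regular covering the image is the fixed set of a finite group, hence totally
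geodesic. The general case follows by passing to a regular cover. Since \wpet\
geodesics minimize length, distances are scaled as claimed in (i).

Let $O^*$ be the orbifold in (ii). A covering of $O^*$ by a surface of genus $g'$ has
degree $4(g'-1)$. So the following completes the proof of Theorem~A.

\begin{prop}
The \wpet\ metric of $T(O^*)$ is $\frac14$ of that of $T_{0,5}$.
\end{prop}

\begin{proof}
Put the marked points at $e_1,\dots,e_4,\infty$, and let $p=\prod(x-e_i)$. The
projective structures on $F_{0,5}$ and on $O^*$ are given by ratios of solutions of
\begin{align}
(p\psi')'+s\psi&=0,&s&=\tfrac94x^2+s_1x+s_0,\label{ode1}\\
py''+\tfrac12p'y'+ry&=0,&r&=\tfrac3{16}x^2+r_1x+r_0.\label{ode2}
\end{align}
The exponent differences at the five points are $0$ and $\frac12$ respectively. The
rule $r=\frac14(s-\frac18p'')$ defines a holomorphic map $E$ of affine bundles with
linear part $\frac14$. By (\ref{dbar}), it suffices to show that
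$E\sigma(X)=\sigma^*(X)$ for all $X$, where $\sigma^*$ is the Fuchsian section of
$O^*$.

The set of such $X$ is closed. It contains the point $p=x^4-1$, where invariance
under $x\mapsto ix$ forces $s_1=s_0=r_1=r_0=0$. We show that it is open.

Products of solutions of (\ref{ode2}) satisfy
\begin{equation}\label{ode3}
pu'''+\tfrac32p'u''+(\tfrac12p''+4r)u'+2r'u=0 .
\end{equation}
Let $\psi_i$ be a nonzero solution of (\ref{ode1}) holomorphic at $e_i$, and put
\[
u_i(x)=\int_{e_i}^x\psi_i(t)(x-t)^{-1/2}\,dt .
\]
This is a multiple of the fractional integral $\p^{-1/2}\psi_i$. Apply $\p^{1/2}$ to
(\ref{ode1}) and use the Leibniz rule. There are no boundary terms, since $p(e_i)=0$.
We obtain
\[
pu_i'''+\tfrac32p'u_i''+(\tfrac38p''+s)u_i'+(\tfrac12s'-\tfrac1{16}p''')u_i
+(\tfrac3{128}p''''-\tfrac18s'')\p^{-1}u_i=0 .
\]
The last coefficient is zero, and what remains is (\ref{ode3}).

Take (\ref{ode1}) to be the Fuchsian equation. Its monodromy is real and the
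$\psi_i$ are fixed vectors of unipotents, so we may normalize them to have monodromy
$\psi_j\mapsto\psi_j+w_{ij}\psi_i$ about $e_i$, with $w_{ij}$ real. Dragging the
paths of integration shows that the monodromy about $e_i$ is $u_i\mapsto-u_i$ and
$u_j\mapsto u_j\pm w_{ij}u_i$ for $j\ne i$. These formulas define a real
four-dimensional representation generated by reflections.

When $E\sigma(X)$ is near $\sigma^*(X)$ it is quasi-Fuchsian, so (\ref{ode3}) has
irreducible monodromy and the $u_i$ span its solutions. That monodromy is then the
quotient of the real representation by a line. The reflections act trivially on the
line, since they have the eigenvalue $-1$ on the quotient. So (\ref{ode3}) has real
traces. The quasi-Fuchsian group is therefore Fuchsian, and
$E\sigma(X)=\sigma^*(X)$.
\end{proof}

\section{Proof of Theorem B}

Fix $X\in M$. As $M$ is a closed analytic set, Proposition~\ref{disks} shows that it
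contains $D_q$ for every nonzero $q\in V_X$. By Teichm\"uller's theorem,
$q\mapsto D_q(\|q\|_1)$ is a closed embedding of the open unit ball of $V_X$ in $M$.
The dimensions agree, so it is onto. This proves the first assertion.

Suppose $\dim M=1$. Then $M$ is a \tec disk, and at each of its points the defining
differential $q$ spans $V_X$. So $[\bar q/\rho]$ is a multiple of $[\bar q/|q|]$.
Pairing with $q$ shows that the factor is the mean of $|q|/\rho$.

Apply this to $(X_t,q_t)$. By Lemma~\ref{cyl}, the mean of $b$ on each cylinder equals
its mean on $X$. Hence all cylinders have the same height, and if there is one, they
fill $X$. The same holds in every direction.

By Masur's theorem \cite{Mas} there are cylinders in two directions. Moving in $M$, we
may assume that these are horizontal and vertical. The two critical graphs cut $X$
into congruent rectangles, with all singular points at corners. The flat coordinate is
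thus well defined up to sign and a lattice $\Lambda$. This gives a branched covering
$\ov X\to(\C/\Lambda)/\pm1$ which pulls $dz^2$ back to $q$. Its branch values and the
images of the punctures are among the four poles of $dz^2$, and each unramified point
over a pole is a puncture. So $M$ is a covering locus over $T_{0,4}$. \qed

\section{Proof of Theorem C}

\subsection{The submanifold}

Let $T=T_{1,3}$. Fix a curve $\gamma$ cutting $F_{1,3}$ into a one-holed torus $R$ and
a thrice-punctured disk $R'$. Identify $R'$, preserving orientation, with the quotient
of $R$ by its elliptic involution, punctured at the branch points. A simple closed
curve $\alpha\subset R$ projects to an arc joining two punctures. Let
$\alpha'\subset R'$ be the curve around that arc. Define
\begin{align*}
M&=\{Y\in T:\ell_{\alpha'}(Y)=2\ell_\alpha(Y)\text{ for all }\alpha\subset R\},\\
\SL&=\{\lambda\in\mathcal{ML}:i(\lambda,\alpha')=2i(\lambda,\alpha)
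\text{ for all }\alpha\subset R\}.
\end{align*}

Write $x_\delta=2\cosh(\ell_\delta/2)$. We use the following classical formulas
(\cite{Oka}, \cite{Gol}). In $R$, the curves $\beta_k$ meeting $\alpha$ once satisfy
\begin{equation}\label{torus}
x_{\beta_k}=2\sqrt{\frac{x_\alpha^2-2+x_\gamma}{x_\alpha^2-4}}\,
\cosh\frac{\tau_\alpha+k\ell_\alpha}2 .
\end{equation}
Next take a four-holed sphere with boundary traces $a,a,c,2$. Let a curve of length
$\ell$, twist $\tau$ and trace $z$ separate the first two boundaries from the others.
The curves $\delta_k$ meeting it twice satisfy
\begin{equation}\label{sphere}
x_{\delta_k}=\frac{a(c+2)}{z-2}+\frac{2(z+c)}{z-2}\sqrt{\frac{z+a^2-2}{z+2}}\,
\cosh(\tau+k\ell/2).
\end{equation}
The other curve meeting both $\delta_0$ and $\delta_1$ twice has trace $z^*$, where
\begin{equation}\label{fricke}
zz^*=x_{\delta_0}^2+x_{\delta_1}^2+a(c+2)(x_{\delta_0}+x_{\delta_1})+2a^2+c^2+2a^2c .
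\end{equation}

Apply (\ref{sphere}) to $R'$, with $a=2$, $c=x_\gamma$ and $z=x_{\alpha'}$, and compare
with the square of (\ref{torus}). We find that the equations
\begin{equation}\label{linear}
\ell_{\alpha'}=2\ell_\alpha,\qquad\tau_{\alpha'}=\tau_\alpha
\end{equation}
imply $\ell_{\beta'_k}=2\ell_{\beta_k}$ for all $k$. Conversely they follow from the
length relations for $\alpha,\beta_0,\beta_1$. So the relations pass from each triangle
of the Farey tessellation to its neighbors. Therefore $M$ is given by (\ref{linear}) in
the Fenchel-Nielsen coordinates of $\{\alpha,\alpha',\gamma\}$, for any one $\alpha$. In
particular $M\cong\R^4$.

In Thurston's compactification, Fenchel-Nielsen coordinates degenerate to Dehn-Thurston
coordinates \cite{FLP}. The limits of (\ref{torus}) and (\ref{sphere}) show that $\SL$
is given by the same two linear equations in those coordinates. Hence $\SL\cong\R^4$,
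multiples of integral multicurves are dense in $\SL$, and $\SL$ is the cone over the
boundary of $M$. So a mapping class preserving $M$ also preserves $\SL$.

\subsection{Twist flows}

Call a function on $T$ {\it tangent} if its Hamiltonian vector field is tangent to $M$.
The \wpet\ form is a multiple of $\sum d\ell\wedge d\tau$ \cite{Wol85}, so this means
that along $M$ the function is annihilated by
\[
2\p_{\tau_\alpha}-\p_{\tau_{\alpha'}}\qquad\text{and}\qquad
\p_{\ell_\alpha}-\p_{\ell_{\alpha'}} .
\]
Smooth functions of tangent functions are tangent. Call a weighted multicurve tangent
if its length is, that is, if its twist flow preserves $M$. The Dehn twist about a
tangent curve preserves $M$. It therefore preserves $\SL$ and the set of tangent
multicurves.

Let $\Sigma_\alpha$ be the four-holed sphere in the complement of $\alpha\cup\alpha'$.

\begin{lem}\label{seed}
The multicurve $\alpha+\alpha'$ and all curves in $\Sigma_\alpha$ are tangent.
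\end{lem}

\begin{proof}
This is clear for $\alpha+\alpha'$ and $\gamma$. Apply (\ref{sphere}) to
$\Sigma_\alpha$, with $a=x_\alpha$, $c=x_{\alpha'}$ and $z=x_\gamma$. On $M$ we have
$c=a^2-2$, and the derivative along $\p_{\ell_\alpha}-\p_{\ell_{\alpha'}}$ satisfies
$\dot c=-a\dot a$. So both $a(c+2)$ and $(z+c)^2(z+a^2-2)$ have derivative zero, and the
$\delta_k$ are tangent. Every curve in $\Sigma_\alpha$ is obtained from $\gamma$,
$\delta_0$ or $\delta_1$ by Dehn twists about $\gamma$ and $\delta_0$.
\end{proof}

\begin{prop}\label{descent}
Every integral multicurve $\lambda\in\SL$ is tangent.
\end{prop}

\begin{proof}
We use induction on $i(\lambda,\gamma)$. If $i(\lambda,\alpha)=0$ for some
$\alpha\subset R$, then $\lambda$ is a combination of $\alpha+\alpha'$ and a curve in
$\Sigma_\alpha$, and Lemma~\ref{seed} applies. This includes the case
$i(\lambda,\gamma)=0$.

Otherwise $\lambda\cap R$ consists of three bands of arcs, of widths $a_1,a_2,a_3$, at
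least two of them positive. Band $j$ is disjoint from a curve $\alpha_j$. The arc of
$R'$ disjoint from $\alpha_j'$ meets each $\alpha'$ twice as often as the arc of $R$
disjoint from $\alpha_j$ meets $\alpha$, and these intersection numbers determine a
system of arcs. So $\lambda\cap R'$ consists of three bands of the same widths. Its
band $j$ is disjoint from $\alpha'_j$ and encircles one puncture.

Put $N=a_1+a_2+a_3$. View $\lambda$ as a measured foliation, and thicken $\gamma$ to an
annulus $(\R/2N\Z)\times[0,1]$ with vertical leaves. In $R$, band $j$ joins $m_j+s$ to
$m_j+N-s$ for $|s|\le a_j/2$. In $R'$, it joins $n_j+s'$ to $n_j-s'$ for
$0<s'\le a_j$. The two sides orient $\gamma$ oppositely, so we may take
\[
m_{j+1}-m_j=\tfrac12(a_j+a_{j+1}),\qquad n_{j+1}-n_j=-(a_j+a_{j+1}).
\]
Hence the intervals $I_j\subset\R$ with center $m_j-n_j$ and length $3a_j$ are
consecutive. Their total length is $3N$.

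Let $a_j>0$ and $u\equiv m_j-n_j\pmod N$. A leaf of band $j$ in $R$ can be joined to a
leaf of band $j$ in $R'$ by two segments in the annulus, with horizontal displacements
$u+N/2\pm(N/2-s-s')$. This gives a curve $\delta(u)\subset\Sigma_{\alpha_j}$ meeting
$\gamma$ twice. Choosing $s,s'$ as well as possible, we get
\begin{equation}\label{bound}
i(\lambda,\delta(u))\le\max(|2u+N|,\,N-3a_j).
\end{equation}
If a multiple of $N$ is interior to $I_j$, we can choose $u$ with $|u|<3a_j/2$ and
$|u|\le N/2$. This leaves three cases.

\medskip\noindent{\it Case 1: there are $j$ and $u$ with $|u|<\min(N/2,3a_j/2)$.}
The curves $\delta_0=\delta(u)$ and $\delta_1=\delta(u-N)$ differ by a half twist about
$\gamma$. By (\ref{bound}), $i_k=i(\lambda,\delta_k)\le N+2|u|$. Let $\gamma^*$ be the
other curve meeting both of them twice; it is the image of $\gamma$ under a Dehn twist
about $\delta_0$. Put $m=i(\lambda,\alpha_j)=N-a_j$. Letting the hyperbolic structure
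tend to $\lambda$ in (\ref{fricke}) gives
\[
i(\lambda,\gamma)+i(\lambda,\gamma^*)=\max(2i_0,\,2i_1,\,3m+i_0,\,3m+i_1,\,4m)<4N .
\]
So $i(\lambda,\gamma^*)<2N=i(\lambda,\gamma)$. We undo the twist and apply the induction
hypothesis.

\medskip\noindent{\it Case 2: there is $j$ with $m_j-n_j\equiv N/2$ and $3a_j>N$.}
For $u=-N/2$ we can make both displacements zero, using interior leaves of the bands.
So $\delta(u)$ is a component of $\lambda$. It is tangent and lies in $\SL$. Deleting it
leaves a multicurve in $\SL$ which meets $\gamma$ fewer times, and induction applies.

\medskip\noindent{\it Case 3: no multiple of $N$ is interior to any $I_j$.}
Then $a_1=a_2=a_3=N/3$, and $m_j-n_j\equiv N/2$ for all $j$. For each $j$ the curve
$\delta^j=\delta(-N/2)$ is tangent, is disjoint from $\lambda$, and crosses the annulus
vertically at $n_j\pm N/3$. The curves $\delta^1$ and $\delta^2$ share one such
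segment, so they can be made to meet at most once. Modulo two they are homologous in the
closed torus to $\alpha_1$ and $\alpha_2$, so they meet exactly once.

Let $\epsilon$ be the boundary of a neighborhood of $\delta^1\cup\delta^2$. Then
$x_\epsilon$ is a polynomial in the traces of $\delta^1$, $\delta^2$ and the Dehn twist
of one about the other. So $\epsilon$ is tangent. The multicurve $\lambda$ is supported
on $\epsilon$ and at most one curve enclosing two punctures. Rotation of the annulus by
$2N/3$ extends to a homeomorphism which preserves $\lambda$ and permutes the punctures
cyclically. Hence no such curve occurs, and $\lambda$ is a multiple of $\epsilon$.
\end{proof}

\subsection{Grafting}

For a weighted multicurve $\lambda$, the projective structure $\Gr_\lambda Y$ is
obtained by cutting $Y$ along $\lambda$ and inserting flat cylinders whose heights are
the weights. On a cylinder we use the flat coordinate $w=x+iy$, with $x$ running along
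the geodesic; then $e^w$ is a projective chart. By Thurston's theorem, $\Gr$ extends to
a homeomorphism $\mathcal{ML}\times T\to P$ (\cite{KT}, \cite[\S2]{McM98}). The holonomy
map from $P$ to the variety of characters with parabolic cusps is a local biholomorphism
\cite{Luo}.

Put $Z=\Gr(\SL\times M)$. This is a closed subset of $P$, homeomorphic to $\R^8$. Call a
point of $Z$ {\it simple} if $\lambda$ is a multiple of an integral multicurve. Simple
points are dense.

\begin{lem}\label{analytic}
$Z$ is an irreducible complex analytic set of dimension four. Along $\sigma(M)$ it is
smooth, and is the complexification of $\sigma(M)$.
\end{lem}

\begin{proof}
In trace coordinates $M$ is semialgebraic of dimension four, so its Zariski closure has
complex dimension four. Let $\widehat Z\subset P$ be the preimage of this closure.

Twisting $Y$ along $\lambda$ for time $t$ gives a character which is entire in $t$, and
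at $t=\pm i$ it is the holonomy of $\Gr_\lambda Y$. For a simple point,
Proposition~\ref{descent} puts this character in $M$ for real $t$. So it lies in the
Zariski closure for all $t$. Hence $Z\subset\widehat Z$.

The singular set of $\widehat Z$ has real dimension at most six. Its complement in $Z$ is
therefore dense and connected, and by invariance of domain it is a component of the
regular locus. So $Z$ is an irreducible component of $\widehat Z$. Being a topological
manifold, it is also locally irreducible. By (\ref{dbar}), the real analytic submanifold
$\sigma(M)\subset Z$ is totally real. Its complexification is a smooth four-dimensional
germ in $Z$, and so equals $Z$ near $\sigma(M)$.
\end{proof}

Let $\Gr_\lambda Y=\sigma(X)+\phi$, with $\lambda$ any weighted multicurve. The Thurston
metric $\hat\rho$ is hyperbolic on the part $\SH$ coming from $Y$ and flat on the union
$\SC$ of the cylinders. It is $C^{1,1}$ and has area $A+\ell_\lambda(Y)$, where $A=6\pi$.
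It is also the pointwise infimum of the Poincar\'e metrics of projectively immersed round
disks \cite{KP}. The Schwarz lemma and Nehari's univalence bound thus give
\begin{equation}\label{lower}
\hat\rho\ge\rho,\qquad\hat\rho\ge\tfrac23|\phi| .
\end{equation}
Conversely, suppose the Schwarzian in a coordinate $z$ is at most $r^{-2}$ on a disk of
radius $r$. By normal families there is a round disk of comparable size about the center,
so $\hat\rho\le{\rm const}\cdot r^{-2}|dz|^2$ there.

Let $L(\delta)$ and $\ell_q(\delta)$ be the infimal lengths of a curve $\delta$ in
$\hat\rho$ and in $|q|$. These bounds give a universal constant $C$ with the following
property.
\begin{itemize}
\item[$(*)$] If $X_n\to X$, $s_n\to\infty$ and $\phi_n/s_n^2\to q\ne0$, then all limit
points of $L_n(\delta)/s_n$ lie between $C^{-1}\ell_q(\delta)$ and $C\ell_q(\delta)$.
\end{itemize}
By construction
\begin{equation}\label{length}
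\max(\ell_\delta(Y),i(\lambda,\delta))\le L(\delta)\le\ell_\delta(Y)+i(\lambda,\delta).
\end{equation}
Hence at simple points of $Z$,
\begin{equation}\label{compare}
L(\beta)\le L(\beta')\qquad\text{for every }\beta\subset R .
\end{equation}

\begin{prop}\label{complex}
$M$ is a complex submanifold, and $\pi(Z)=M$.
\end{prop}

\begin{proof}
Fix $\alpha,\beta\subset R$ meeting once. Each $X\in T$ is a punctured elliptic curve, and
the differentials $dz^2$ span a holomorphic line bundle over $T$. Let $\Omega$ be the open
set where $\ell_{dz^2}(\beta)>C^2\ell_{dz^2}(\beta')$. By $(*)$ and (\ref{compare}), the
map from $Z$ to the rank two affine bundle $P/\C\,dz^2$ is proper over $\Omega$.

Let $G$ be the complement of the closure of $\pi(Z)$. We claim that $\Omega$ meets the
boundary of $G$. Choose $X_0\in M$ with $\ell_\alpha,\tau_\alpha$ fixed and $\ell_\gamma$
very small. Write its completion as $\C/(\Z+\tau\Z)$, with $\alpha$ and $\beta$ homologous
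to $1$ and $\tau$. Then $\tau$ stays in a compact set, while $R'$ lies in a small flat
disk and $\ell_{dz^2}(\beta')$ is small. Replacing $\tau$ by $\tau+t$, and leaving that
disk alone, gives a path in $\Omega$. At integer times it passes through the points
$T_\alpha^nX_0$, where $T_\alpha$ is the Dehn twist.

Let $K$ be a compact neighborhood of $X_0$. By $(*)$ and the bounds preceding it, the
ratios $L(\beta)/L(\alpha)$ and $L(\beta')/L(\alpha)$ are bounded among all structures
over $K$ grafted along multicurves. The usual inequalities for lengths and intersection
numbers under twisting, with (\ref{length}), give
\[
L(T_\alpha^{-n}\beta)\ge\tfrac12|n|L(\alpha)-L(\beta).
\]
For large $|n|$ this exceeds $L(\beta')$. Since $T_\alpha$ fixes $\beta'$,
(\ref{compare}) fails for all such structures over $T_\alpha^nK$. So $T_\alpha^nX_0\in G$.
As $X_0\in\pi(Z)$, the claim follows.

Let $B\subset\Omega$ be a coordinate ball about a boundary point of $G$. It meets both $G$
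and $\pi(Z)$. Trivialize $P/\C\,dz^2$ over $B$. The map $Z|_B\to B\times\C^2$ is proper,
with fibers in affine lines, so it is finite. Its image is a hypersurface $Z'$. The set
$B_1=\{X:(X,0)\in Z'\}$ is a proper analytic subset of $B$. The complement of $Z'$ is
pseudoconvex, so $-\log{\rm dist}(0,Z'_X)$ is plurisubharmonic on $B\setminus B_1$. It is
$-\infty$ on the open set $B\cap G$, hence everywhere. Thus $\pi(Z)\cap B\subset B_1$.

So $\pi|_Z$ has rank at most two on a nonempty open set, and by irreducibility on the
whole regular locus. At $\sigma(X)$, $X\in M$, the image of $d\pi$ contains the real
four-dimensional space $T_XM$. Therefore $T_XM$ is complex, and $M$ is a complex
submanifold. The analytic set $\pi^{-1}(M)$ contains $\sigma(M)$, hence its
complexification, hence $Z$.
\end{proof}

\begin{lem}\label{pairing}
Let $\Gr_\lambda Y=\sigma(X)+\phi\in Z$, and put $\ell=\ell_\lambda(Y)$. In the \tec norms,
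\[
\|\phi\|\le\tfrac32(\ell+A),\qquad\|\phi|_{T_XM}\|\ge\frac{\ell^2}{4(\ell+A)} .
\]
\end{lem}

\begin{proof}
By continuity we may assume the point is simple. The first bound is (\ref{lower}). The path
$\pi(\Gr_{t\lambda}Y)$ lies in $M$. Differentiating it shows that the Beltrami differential
equal to $d\bar w/dw$ on $\SC$ and to $0$ on $\SH$ is tangent to $M$. So it suffices to bound
$\int_\SC\phi(w)\,dx\,dy$ from below in absolute value.

Put $u=\log(\hat\rho/\rho)\ge0$. On $\SC$ we have
\[
\phi=-\tfrac12+u_{ww}+\tfrac12u_w^2,\qquad u_{xx}+u_{yy}=-2e^{-u}.
\]
Since $u_{xx}$ integrates to zero around the cylinders,
\begin{align*}
-2\operatorname{Re}\int_\SC\phi
&=\int_\SC\Big(1-e^{-u}-\tfrac14(u_x^2-u_y^2)\Big)dx\,dy\\
&\ge\int_\SC(e^u-1)\rho-\frac14\int_X|\nabla u|^2 .
\end{align*}
On $X$ we have $\Delta u=2(\hat\rho\,1_\SH-\rho)$. The function $u$ is bounded and the
punctures have capacity zero, so Green's formula gives
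\[
\int_X|\nabla u|^2=2\int_\SC u\rho-2\int_\SH u(e^u-1)\rho .
\]
Using $1-e^{-u}\le u\le e^u-1$, we get
\[
-4\operatorname{Re}\int_\SC\phi\ge\int_\SC(e^u-1)\rho+\int_\SH(e^u-1)^2e^{-u}\rho .
\]
Let $I=\int_\SH(e^u-1)\rho$. Since $\int_X(e^u-1)\rho=\ell$, the first term on the right is
$\ell-I\ge0$. Since $\int_\SH e^u\rho=A$, the second is at least $I^2/A$ by Cauchy-Schwarz.
Finally
\[
(\ell-I)+\frac{I^2}A\ge\frac{(\ell-I)^2}\ell+\frac{I^2}A\ge\frac{\ell^2}{\ell+A}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{claim}
$M$ is totally geodesic.
\end{claim}

\begin{proof}
Let $P_M$ be the quotient of $P|_M$ by the conormal bundle of $M$. It is a connected complex
manifold of dimension four. Let $r:Z\to P_M$ be the projection. By Lemma~\ref{pairing},
\begin{equation}\label{growth}
\|\phi\|\le{\rm const}\cdot(1+\|\phi|_{T_XM}\|)\qquad\text{on }Z .
\end{equation}
So $r$ is proper. Its fibers lie in affine lines, so it is a finite branched covering.

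By Lemma~\ref{pairing} again, $\phi|_{T_XM}=0$ only when $\lambda=0$. So the fiber of $r$
through $\sigma(X)$ is that one point. By (\ref{dbar}), $r\circ\sigma$ embeds $M$ as a totally
real submanifold of $P_M$. With Lemma~\ref{analytic} this shows that $r$ is a local
biholomorphism at $\sigma(X)$. Hence $r$ has degree one, and is a biholomorphism.

On each fiber, $r^{-1}$ is entire and has linear growth by (\ref{growth}), so it is affine. Thus
$Z$ is a holomorphic affine subbundle of $P|_M$, modelled on a holomorphic rank two subbundle
$V'$ of the cotangent bundle. Since $\sigma|_M$ is a section of $Z$, its $\bar\p$-derivative
takes values in $V'$. By (\ref{dbar}), $V'_X=V_X$. So $TM^\perp$, the annihilator of $V'$, is
holomorphic.
\end{proof}

\begin{claim}
$M$ is not a covering locus.
\end{claim}

\begin{proof}
Suppose it is, for a covering $h$ of degree $k$. The base has type $(0,5)$ or $(1,2)$, and
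$k\ge2$. A generic quadratic differential $q$ on the base has simple poles at all punctures, and
has one or two zeros respectively. The differential $h^*q$ has at most three poles on a torus,
hence at most three zeros. So the base has type $(0,5)$ and $k\le3$.

If $k=3$, all zeros of $h^*q$ lie over the zero of $q$. No pole of $q$ can then have a preimage
of local degree three, so each has an unramified preimage. This gives $h^*q$ five poles, which
is impossible.

If $k=2$, every surface in $M$ has a nontrivial conformal involution. Choose one in which
$\gamma$ is the unique shortest geodesic and the metric on $R'$ is generic. The involution
preserves $\gamma$, hence $R'$. But a generic metric on $R'$ has no nontrivial orientation
preserving isometry, a contradiction.
\end{proof}

This proves Theorem~C.

\begin{thebibliography}{McM98}

\bibitem[BS]{BS} F. Benirschke, C. Serv\'an, Isometric embeddings of \tec spaces are covering
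constructions, {\em Adv. Math.} (2024), arXiv:2305.04153.

\bibitem[BMS]{BMS} F. Bonsante, G. Mondello, J.-M. Schlenker, A cyclic extension of the
earthquake flow I, {\em Geom. Topol.} {\bf 17} (2013).

\bibitem[BM]{BM} J. Brock, D. Margalit, \wpet\ isometries via the pants complex, {\em Proc.
Amer. Math. Soc.} {\bf 135} (2007).

\bibitem[Dum]{Dum} D. Dumas, The Schwarzian derivative and measured laminations on Riemann
surfaces, {\em Duke Math. J.} {\bf 140} (2007).

\bibitem[EK]{EK} C. Earle, I. Kra, On isometries between \tec spaces, {\em Duke Math. J.}
{\bf 41} (1974).

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, Travaux de Thurston sur les surfaces,
{\em Ast\'erisque} {\bf 66--67} (1979).

\bibitem[Fei]{Fei} B. Feix, Hyperk\"ahler metrics on cotangent bundles, {\em J. Reine Angew.
Math.} {\bf 532} (2001).

\bibitem[Gar]{Gar} F. Gardiner, Schiffer's interior variation and quasiconformal mapping,
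{\em Duke Math. J.} {\bf 42} (1975).

\bibitem[Gol]{Gol} W. Goldman, Trace coordinates on Fricke spaces of some simple hyperbolic
surfaces, {\em Handbook of \tec Theory II}, EMS (2009).

\bibitem[HZ]{HZ} T. Hu, K. Zuo, Finiteness of algebraic \wpet\ totally geodesic curves in pointed
moduli spaces, arXiv:2610.35086.

\bibitem[Jia]{Jia} L. Jia, Totally geodesic submanifolds of \tec space in complex dimension at
least three, arXiv:2609.15602.

\bibitem[KT]{KT} Y. Kamishima, S. P. Tan, Deformation spaces on geometric structures, {\em Adv.
Stud. Pure Math.} {\bf 20} (1992).

\bibitem[Katz]{Katz} N. Katz, {\em Rigid Local Systems}, Ann. of Math. Studies {\bf 139} (1996).

\bibitem[KP]{KP} R. Kulkarni, U. Pinkall, A canonical metric for M\"obius structures and its
applications, {\em Math. Z.} {\bf 216} (1994).

\bibitem[Loh]{Loh} J. Lohkamp, Harmonic diffeomorphisms and \tec theory, {\em Manuscripta Math.}
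{\bf 71} (1991).

\bibitem[Luo]{Luo} F. Luo, Monodromy groups of projective structures on punctured surfaces,
{\em Invent. Math.} {\bf 111} (1993).

\bibitem[Mas]{Mas} H. Masur, Closed trajectories for quadratic differentials with an application
to billiards, {\em Duke Math. J.} {\bf 53} (1986).

\bibitem[MW]{MW} H. Masur, M. Wolf, The \wpet\ isometry group, {\em Geom. Dedicata} {\bf 93}
(2002).

\bibitem[McM98]{McM98} C. McMullen, Complex earthquakes and \tec theory, {\em J. Amer. Math. Soc.}
{\bf 11} (1998).

\bibitem[McM00]{McM00} C. McMullen, The moduli space of Riemann surfaces is K\"ahler hyperbolic,
{\em Ann. of Math.} {\bf 151} (2000).

\bibitem[MMW]{MMW} C. McMullen, R. Mukamel, A. Wright, Cubic curves and totally geodesic
subvarieties of moduli space, {\em Ann. of Math.} {\bf 185} (2017).

\bibitem[Oka]{Oka} T. Okai, Effects of a change of pants decompositions on their Fenchel-Nielsen
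coordinates, {\em Kobe J. Math.} {\bf 10} (1993).

\bibitem[Sch]{Sch} G. Schumacher, Harmonic maps of the moduli space of compact Riemann surfaces,
{\em Math. Ann.} {\bf 275} (1986).

\bibitem[Ser]{Ser} C. Serv\'an, Local rigidity of covering constructions and \wpet\ subvarieties
of the moduli space of curves, preprint.

\bibitem[Siu]{Siu} Y.-T. Siu, The complex-analyticity of harmonic maps and the strong rigidity of
compact K\"ahler manifolds, {\em Ann. of Math.} {\bf 112} (1980).

\bibitem[Wan]{Wan} T. Wan, Constant mean curvature surface, harmonic maps, and universal \tec
space, {\em J. Diff. Geom.} {\bf 35} (1992).

\bibitem[Wolf]{Wolf} M. Wolf, The \tec theory of harmonic maps, {\em J. Diff. Geom.} {\bf 29}
(1989).

\bibitem[Wol85]{Wol85} S. Wolpert, On the \wpet\ geometry of the moduli space of curves,
{\em Amer. J. Math.} {\bf 107} (1985).

\bibitem[Wol03]{Wol03} S. Wolpert, Geometry of the \wpet\ completion of \tec space, {\em Surveys
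in Diff. Geom.} {\bf 8} (2003).

\bibitem[Wol12]{Wol12} S. Wolpert, Geodesic-length functions and the \wpet\ curvature tensor,
{\em J. Diff. Geom.} {\bf 91} (2012).

\bibitem[Wr]{Wr} A. Wright, Totally geodesic submanifolds of \tec space, {\em J. Diff. Geom.}
{\bf 115} (2020).

\bibitem[ZT]{ZT} P. Zograf, L. Takhtajan, On Liouville's equation, accessory parameters, and the
geometry of \tec space for Riemann surfaces of genus 0, {\em Math. USSR Sb.} {\bf 60} (1988).

\end{thebibliography}
\end{document}
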